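Claude

*Autonomous unpublished manuscript*

# FOCK MODELS OF UNITARY REPRESENTATIONS AND KRONHEIMER'S METRIC

**Abstract** *We extend the Brylinski-Kostant model from minimal representations to all irreducible unitary representations of a connected linear semisimple Lie group. Such a representation acts on a Hilbert space of holomorphic sections over a finite union $\Xi$ of nilpotent $K$-orbits. We prove that its norm lies between the Bergman norms with weights $e^{-(2\pm\varepsilon)\rho}$, where $\rho$ is the potential of Kronheimer's metric, and that its reproducing kernel equals $e^{(2+o(1))\rho}$ on the diagonal. In the classical limit the number operator becomes $\rho$, and the creation operators become the Vergne diffeomorphism. Nothing is assumed about the orbits or the $K$-multiplicities.*

*Mathematics Subject Classification 2020*: 22E46, 53D50, 53C26, 32A36.

Introduction

1. The Fock model of a unitary representation
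2. Kronheimer's potential
3. Semi-classical measures
4. Norms on an induced module
5. Transport along Nahm's flow
6. The classical limit of the Fock model
7. The norm and the reproducing kernel

References

**Introduction.** — A nilpotent orbit of a real semisimple group $G_{\mathbb R}$ has in general no invariant polarization. By [Kronheimer,1990] and [Vergne,1995] it does carry a Kähler structure invariant under a maximal compact subgroup, which identifies it with a nilpotent $K$-orbit in $\mathfrak p$. R. Brylinski [1998a] proposed to quantize this structure. The representation should act on holomorphic sections over the $K$-orbit, an element of $\mathfrak p_{\mathbb R}$ should act as a multiplication operator plus its adjoint, and the Kähler potential $\rho$ should be the energy.

This has been carried out for minimal representations ([Brylinski-Kostant,1994], [Brylinski,1998b], [Achab-Faraut,2011], [Achab,2011], [Hilgert-Kobayashi-Möllers-Ørsted,2012]) and for scalar highest weight representations ([Möllers,2012]). In these cases $K$ acts without multiplicity, and the inner product is computed on one $K$-type after another. For instance, Achab and Faraut find a ${}_1F_2$ function for the reproducing kernel, and for the weight a Meijer $G$-function which changes sign.

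For larger orbits, deformation quantization produces Harish-Chandra modules with the expected $K$-types ([Leung-Yu,2018], [Losev-Yu,2023]). Unitarity is now known for large classes of representations ([Davis-Vilonen,2023], [Yu,2026], [Adams-Ionov-Mason-Brown-Vogan,2026]). These results give the sign of the invariant form, but not its size. As far as we know, it has remained open whether the resulting Hilbert spaces are related to Kronheimer's metric.

We prove that they are, for every infinite dimensional irreducible unitary representation $\pi$ of a connected linear semisimple group. In Section 1 we realize $\pi$ on a Hilbert space $\mathcal H$ of sections of a vector bundle over $\Xi$, the union of the open $K$-orbits of its associated variety. This step is algebraic and uses known results.

The first main result (Theorem 6.2) is that the classical limit of this model is the Kronheimer-Vergne structure. The number operator has symbol $\rho$, and the creation operators have as symbols the coordinates of the Vergne diffeomorphism.

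The second main result (Theorems 7.1 and 7.2) determines the inner product up to subexponential factors. For $0<\varepsilon<2$,

$$C^{-1}\int_\Xi|f|^2e^{-(2+\varepsilon)\rho}\,dv\ \le\ \|f\|^2\ \le\ C\int_\Xi|f|^2e^{-(2-\varepsilon)\rho}\,dv ,$$

and the reproducing kernel satisfies

$$\log\mathcal K(w,w)\sim2\rho(w)\qquad(w\to\infty\text{ in }\Xi).$$

Thus $\mathcal H$ is a Bergman space for Kronheimer's metric, up to an arbitrarily small change of Planck's constant, and the metric can be recovered from the representation. The theorems describe representations already known to be unitary. They do not produce new ones.

The main new tool is a quantum version of Nahm's flow (Section 5). It is a parabolic equation whose generator has degree one in $\mathfrak p$. It moves a vector of small $K$-type to a prescribed nilpotent element $\xi$, while raising its degree by only $\rho(\xi)$. The theorem of Schmid and Vilonen [2000] on wave front cycles shows that this degree is optimal. The norms are then compared through their determinants, an idea familiar from pluripotential theory ([Berman-Boucksom,2010]).

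**1. The Fock model of a unitary representation.** — Let $G_{\mathbb R}$ be a connected linear semisimple Lie group, $K_{\mathbb R}$ a maximal compact subgroup, $K$ its complexification, and $\mathfrak g=\mathfrak k\oplus\mathfrak p$ the complexified Cartan decomposition. We identify $\mathfrak g$ with its dual by a positive multiple $B$ of the Killing form, and write $|\cdot|$ for the associated Hermitian norm. Fix orthonormal bases $P_1,\dots,P_D$ of $\mathfrak p_{\mathbb R}$ and $(Y_a)$ of $\mathfrak k_{\mathbb R}$. The coordinates on $\mathfrak p$ are $w_j=B(w,P_j)$. Let $\mathcal N\subset\mathfrak p$ and $\mathcal N_{\mathbb R}\subset\mathfrak g_{\mathbb R}$ be the nilpotent cones.

Let $\pi$ be an infinite dimensional irreducible unitary representation, and $X$ its space of $K$-finite vectors. Put $\hat Y=-i\,d\pi(Y)$ and $\Omega=\sum\hat Y_a^2$. Since the Casimir operator is scalar,

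$$\sum_j\hat P_j^2=\Omega+c_\pi .\tag{1}$$

Let $X(R)$ be the sum of the $K$-types on which $\Omega\le R^2$, and $Q_R$ the orthogonal projection onto it. An operator $\hat Y$ changes $\sqrt\Omega$ by a bounded amount. By (1), its norm on $X(R)$ is $O(R+1)$.

Let $(F_n)_{n\ge0}$ be a $K$-stable good filtration of $X$. Then $F_n\subset X(C(n+1))$, and $\operatorname{gr}X$ is a graded $\mathbb C[\mathfrak p]$-module on which $w_j$ acts through $\hat P_j$. Its support $Z\subset\mathcal N$ is the associated variety, of pure dimension $d\ge1$ ([Vogan,1991]). Let $\Xi$ be the union of the $K$-orbits of dimension $d$ in $Z$. We call the filtration *reduced* if $\operatorname{gr}X$ is a torsion free module over the reduced ring $\mathbb C[Z]$.

PROPOSITION 1.1. — *There exists a reduced filtration.*

*Proof.* This follows from known results; see also [Losev,2023]. The module $X$ is the space of sections of an irreducible regular holonomic twisted $\mathcal D$-module on the flag variety. The moment map sends the characteristic variety of this module onto $Z$ ([Borho-Brylinski,1985]; a singular infinitesimal character is treated by translation). By [Kashiwara-Kawai,1981], §5.1, the $\mathcal D$-module has a good filtration whose graded module is annihilated by the ideal of the characteristic variety. Taking sections, we get a good filtration $F'$ of $X$ such that the ideal of $Z$ in $\mathbb C[\mathfrak g]$ annihilates $\operatorname{gr}'X$. In particular $F'$ is $K$-stable.

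Being irreducible, $X$ is a pure module. So it has a good filtration $F''\supset F'$ whose graded module has no nonzero submodule of dimension $<d$ ([Björk,1993], Appendix IV). Consider the Rees modules which contain that of $F'$ with a quotient of dimension $<d$. They all lie in the Rees module of $F''$, so there is a largest one, and it is $K$-stable. By maximality its graded module has no nonzero submodule of dimension $<d$. It agrees with $\operatorname{gr}'X$ at the generic points of $Z$, hence it is a torsion free $\mathbb C[Z]$-module. ∎

We fix any reduced filtration. Let $X_n$ be the orthogonal complement of $F_{n-1}$ in $F_n$, and let $N$ be the *number operator*, equal to $n$ on $X_n$. We identify $X_n$ with $\operatorname{gr}_nX$. The same orthogonal splitting underlies the short star-products of [Etingof-Stryker,2020].

The restriction of $\operatorname{gr}X$ to $\Xi$ is a $K$-equivariant vector bundle $\mathcal V$, and $\operatorname{gr}X$ embeds into its space of sections. Thus $X$ becomes a space of holomorphic sections of $\mathcal V$, on which $K$ acts in the natural way. We denote its completion by $\mathcal H$.

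For $v\in\mathfrak p_{\mathbb R}$ the operator $\hat v$ is symmetric and maps $F_n$ into $F_{n+1}$. Therefore

$$\hat v=M_v+L_v+M_v^*,\tag{2}$$

where $M_v:X_n\to X_{n+1}$ is the multiplication by $B(w,v)$, and $L_v$ preserves $X_n$. We write $M_j$ and $L_j$ when $v=P_j$. The term $L_v$ vanishes if the Cartan involution acts on $X_n$ by $(-1)^n$. We will see that it always disappears in the classical limit.

*Example 1.* For the spherical minimal representations of [Achab-Faraut,2011], $\Xi$ is the minimal $K$-orbit, $\mathcal V$ is trivial, each $X_n$ is irreducible, and $L_v=0$. Formula (2) is then the formula of Brylinski and Kostant.

**2. Kronheimer's potential.** — For $\xi=\xi_{\mathfrak k}+\xi_{\mathfrak p}\in\mathfrak g_{\mathbb R}$ and $\eta\in\mathfrak p_{\mathbb R}$, consider the real form of Nahm's equations

$$\xi'=[\eta,\xi],\qquad\eta'=[\xi_{\mathfrak k},\xi_{\mathfrak p}].\tag{3}$$

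Let $\mathcal M$ be the set of solutions on $[0,\infty[$ which are $O(1/t)$ at infinity. Put

$$w=\tfrac12(\xi_{\mathfrak p}+i\eta),\qquad\rho=\int_0^\infty|\eta(t)|^2dt .$$

Then $w'=i[\xi_{\mathfrak k},w]$. The next theorem is due to Kronheimer [1990] and Vergne [1995]. For the potential see [Brylinski,1998a].

THEOREM 2.1. — (i) *The values $\xi(0)$ and $w(0)$ define bijections of $\mathcal M$ onto $\mathcal N_{\mathbb R}$ and onto $\mathcal N$. The resulting map $\xi\mapsto w$ is a $K_{\mathbb R}$-equivariant diffeomorphism of each $G_{\mathbb R}$-orbit onto its Kostant-Sekiguchi partner.*

(ii) *On each $K$-orbit, $\omega=2i\partial\bar\partial\rho$ is a Kähler form. It corresponds, up to sign, to the Kirillov-Kostant form. For $v\in\mathfrak p_{\mathbb R}$ and $Y\in\mathfrak k_{\mathbb R}$,*

$$\frac d{ds}\Big|_{s=0}\rho\bigl(e^{s\operatorname{ad}v}\xi\bigr)=-B(\eta,v),\qquad\frac d{ds}\Big|_{s=0}\rho\bigl(e^{is\operatorname{ad}Y}w\bigr)=B(\xi,Y).\tag{4}$$

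The formulas (4) say that $\rho$ is the Hamiltonian of the rotations $w\mapsto e^{i\theta}w$, and that $\xi_{\mathfrak k}$ is the moment map of $K_{\mathbb R}$. Their constants can be checked along the flow (3).

From now on we regard $\xi,\eta,w,\rho$ as functions on either cone. We have $\rho(\lambda w)=|\lambda|\rho(w)$. For a function $\Phi$ of $w$, let $\nabla_a\Phi$ be its derivative along $w\mapsto e^{is\operatorname{ad}Y_a}w$, and put $|\nabla\Phi|^2=\sum(\nabla_a\Phi)^2$.

Since $\xi$ and $w$ are nilpotent, $B(\xi,\xi)=B(w,w)=0$. Hence $\xi_{\mathfrak p}\perp\eta$, and

$$r:=|\xi_{\mathfrak k}|=|\xi_{\mathfrak p}|=|\eta|=\sqrt2\,|w|,\qquad|\nabla\rho|^2=2|w|^2.\tag{5}$$

LEMMA 2.2. — *There are constants $c,C>0$ such that $-Cr^2\le r'\le-cr^2$ for all solutions in $\mathcal M$. The functions $\xi,\eta,w,\rho$ are continuous on both cones, and $\rho/r$ is bounded above and below by positive constants.*

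*Proof.* A nonzero nilpotent element is not normal. So $|[\xi_{\mathfrak k},\xi_{\mathfrak p}]|\ge c\,r^2$ on $\mathcal N_{\mathbb R}$. By (3),

$$(r^2)''=2\bigl(|[\xi_{\mathfrak k},\xi_{\mathfrak p}]|^2+|[\eta,\xi_{\mathfrak p}]|^2+|[\eta,\xi_{\mathfrak k}]|^2\bigr)\ge2c^2r^4 .$$

Thus $r^2$ is convex and decreases to $0$. Multiplying by $(r^2)'$ and integrating up to infinity gives the upper bound for $r'$. The lower bound is clear from (3).

The decay of $r$ is therefore uniform, so the initial values of $\mathcal M$ form a closed set. The two bijections of Theorem 2.1 are continuous and proper on this set, hence they are homeomorphisms. The continuity of $\rho$ follows by dominated convergence, and the bounds for $\rho/r$ by integration. ∎

LEMMA 2.3. — (i) *For $\varepsilon>0$ there are finitely many homogeneous polynomials $q_i$, of the same degree $m$, such that $e^{-\varepsilon}\rho\le\max|q_i|^{1/m}\le\rho$ on $\mathcal N$.*

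(ii) *On a $K$-orbit $O$ of dimension $d$, the set $\{\rho\le1\}$ has volume $\deg(\overline O)/d!$ for the Liouville measure $dv=(\omega/2\pi)^d/d!$.*

*Proof.* (i) The function $\rho$ is continuous on $\mathcal N$, and plurisubharmonic on a dense Zariski open set. Hence it is plurisubharmonic on $\mathcal N$ ([Demailly,1985], §1). Since it is an exhaustion, $\{\rho\le1\}$ is polynomially convex ([Narasimhan,1962]). This set is circled. So for each point where $\rho=e^\varepsilon$ there is a homogeneous polynomial of modulus $>1$ at that point, and $\le1$ on $\{\rho\le1\}$. We conclude by compactness.

(ii) On a resolution of $\mathbb P(\overline O)$, $\rho$ defines a continuous metric with positive curvature current on $\mathcal O(1)$. The top power of its Chern current has mass $\deg\overline O$ and does not charge proper analytic subsets ([Bedford-Taylor,1982]). Integration in polar coordinates gives the formula. ∎

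LEMMA 2.4. — *For $\varepsilon>0$ there is a $K_{\mathbb R}$-invariant function $\Phi$ on $\mathfrak p$, which is positive, smooth and strictly plurisubharmonic outside $0$, such that $\Phi(\lambda w)=|\lambda|\Phi(w)$ and*

$$e^{-\varepsilon}\rho\le\Phi\le e^\varepsilon\rho\ \text{ on }\mathcal N,\qquad\bigl|\,|\nabla\Phi|^2-2|w|^2\bigr|\le\varepsilon^2\Phi^2\ \text{ on }\mathfrak p .$$

*Proof.* All functions below are homogeneous of degree one, and approximations are uniform on the unit sphere. Let $\psi$ be a smooth probability density on $K$, invariant under conjugation by $K_{\mathbb R}$. The derivatives of $\rho$ along $K$ are continuous on $\mathcal N$. So if the support of $\psi$ is close to the identity, $\psi*\rho$ satisfies the required inequalities strictly on $\mathcal N\setminus\{0\}$, by (5). Fix such a $\psi$. Convolution by $\psi$ turns uniform approximation into approximation together with the derivatives along $K$.

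By Lemma 2.3 and averaging over $K_{\mathbb R}$, there is a continuous positive plurisubharmonic $K_{\mathbb R}$-invariant function $\Phi_1$ on $\mathfrak p$ which is as close to $\rho$ on $\mathcal N$ as we wish. Then $\psi*\Phi_1$ satisfies the inequalities strictly on $\mathcal N\setminus\{0\}$. The last inequality persists on a conic neighbourhood.

Let $q=\sum|I_l|^{1/\deg I_l}$, where the $I_l$ are homogeneous generators of $\mathbb C[\mathfrak p]^K$. This function is plurisubharmonic and $K$-invariant, and it vanishes exactly on $\mathcal N$. Adding $Aq$ does not change $\nabla$. So for large $A$ the function $\psi*(\Phi_1+Aq)$ satisfies the last inequality strictly on $\mathfrak p\setminus\{0\}$.

Finally, smooth $\Phi_1+Aq$ by convolution on $GL(\mathfrak p)$, average over $K_{\mathbb R}$, add a small multiple of $|w|$, and convolve with $\psi$. ∎

Fix a graded $K$-stable subspace $E=X_0\oplus\dots\oplus X_{n_0}$ which generates $\operatorname{gr}X$. We grade $\mathbb C[\mathfrak p]\otimes E$ by the total degree. The fibre $\mathcal V_w$ is a quotient of $E$. We give it the quotient of the metric $\sum_j\rho(w)^{2j}\|e_j\|^2$, where $e_j\in X_j$. Then $|f(\lambda w)|=|\lambda|^n|f(w)|$ for $f\in X_n$. Define

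$$|f|_n=n!\,\sup\{|f(w)|\ :\ w\in\Xi,\ \rho(w)=1\}\qquad(f\in X_n).$$

Since $\operatorname{gr}X$ is torsion free, there is an injective homogeneous module map $\iota=(\iota_\nu):\operatorname{gr}X\to\bigoplus_\nu\mathbb C[Z_\nu]$. Here the $Z_\nu$ are the irreducible components of $Z$, with repetitions. For a polynomial $g$ on $Z_\nu$, let $[g]$ be the maximum of $|g|$ on $\{\rho=1\}$. Put $[f]=\max_\nu[\iota_\nu f]$.

LEMMA 2.5. — (i) *With $\Phi$ as above, every $f\in X_n$ is the image of an element $F\in\mathbb C[\mathfrak p]\otimes E$ of degree $n$ such that $\sup_{\Phi\le1}|F|\le Ce^{2\varepsilon n}[f]$.*

(ii) *On $X_n$ the norms $|f|_n$, $\ n!\,[f]$ and $\bigl(\int_\Xi|f|^2e^{-2\rho}dv\bigr)^{1/2}$ agree up to factors $e^{o(n)}$.*

(iii) *For $\kappa>0$ there is $C$ such that $[g_1][g_2]\le C^{j+1}e^{\kappa m}[g_1g_2]$ for all homogeneous polynomials $g_1,g_2$ on $Z_\nu$, of degrees $m$ and $j$.*

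*Proof.* (i) The domain $U=\{\Phi<e^{-\varepsilon}\}$ is Stein, and $\rho<1$ on $U\cap Z$. By Cartan's Theorem B, the map $\mathcal O(U)\otimes E\to\bigoplus\mathcal O(U\cap Z_\nu)$ has closed range. Apply the open mapping theorem with the compact set $\{\Phi\le e^{-2\varepsilon}\}$, and take the component of degree $n$.

(ii) On $\{\rho=1\}$ we have $|\iota f(w)|\le C|f(w)|$. Together with (i), this compares the first two norms. By integration in polar coordinates, the third norm is $n!$ times the $L^2$-norm on $\{\rho\le1\}$, up to a power of $n$. This bounds it from above. On a resolution of $\mathbb P(Z_\nu)$, every point is the centre of an arbitrarily small disc whose boundary lies over $\Xi$. The maximum principle, the mean value inequality and compactness then bound $[f]$ by $e^{o(n)}$ times that $L^2$-norm.

(iii) This is the Ehrenpreis-Malgrange argument. Cover the resolution by finitely many coordinate balls. Take them so small that, on concentric balls a large fixed number of times bigger, the metric of $\mathcal O(1)$ is within a factor $e^{\kappa/2}$ of a flat one. By the three circles theorem along chains of balls, $|g_2|$ reaches $C^{-j}[g_2]$ on each ball. Let $x$ be a point where $|g_1|=[g_1]$. Cartan's minimum modulus theorem gives a circle centred at $x$, in a complex line of the chart, on which $|g_2|\ge C'^{-j}[g_2]$. Apply the maximum principle to $g_1$ on this circle. ∎

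*Example 1.* On the minimal orbit, $K_{\mathbb R}\times\mathbb R_+$ acts transitively, so $\rho$ is a multiple of $|w|$.

*Example 2.* Let $G_{\mathbb R}=SL(3,\mathbb R)$, with $B$ the trace form. If $w\in\mathcal N$ is unitarily conjugate to the strictly upper triangular matrix with entries $w_{12}=a$, $w_{13}=b$, $w_{23}=c$, then

$$\rho(w)=\Bigl(\bigl(|a|^{2/3}+|c|^{2/3}\bigr)^3+|b|^2\Bigr)^{1/2}.$$

This is the formula of [Kobak-Swann,2000], §5, in our normalization.

**3. Semi-classical measures.** — We need a simple form of the operator calculus of the orbit method; compare [Nelson-Venkatesh,2021]. Let $h$ tend to $0$ along a sequence. For a polynomial $u$ on $\mathfrak g_{\mathbb R}$, let $u_h$ be the operator obtained by substituting $h\hat Y$ for $B(\cdot,Y)$, in any fixed order. On $X(R/h)$ the operators $u_h$ are bounded uniformly in $h$, and $u\mapsto u_h$ is a $*$-homomorphism up to $O(h)$.

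Let $T_h$ be positive operators on $X(R/h)$ with bounded traces. Then, along a subsequence,

$$\operatorname{tr}(T_hu_h)\to\int u\,d\mu$$

for a positive measure $\mu$ with compact support. The centre of $U(\mathfrak g)$ acts by scalars, so $\mu$ is carried by $\mathcal N_{\mathbb R}\cap\{r\le R\}$.

If $T_h$ is the projection on a unit vector, we call $\mu$ a *limit measure of these vectors*. If $T_h$ is $h^d$ times the projection on a subspace $S_h$, we call $\mu$ a *limit measure of these subspaces*. By averaging over an orthonormal basis we get:

$(*)$ *If a limit measure of the $S_h$ charges an open set, then so does a limit measure of some unit vectors $y_h\in S_h$.*

For $\varphi\in C_c^\infty(\mathfrak g_{\mathbb R})$ put

$$\pi_h(\varphi)=\int\varphi(Y)\pi(\exp hY)\,dY,\qquad\tilde\varphi(\xi)=\int\varphi(Y)e^{iB(\xi,Y)}dY .$$

We will use the following theorem of [Barbasch-Vogan,1980] and [Schmid-Vilonen,2000].

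THEOREM 3.1. — *As $h\to0$, $\ h^d\operatorname{tr}\pi_h(\varphi)\to\int\tilde\varphi\,d\beta$. Here $\beta$ is the sum of the Liouville measures of the real orbits which correspond to the $K$-orbits $O\subset\Xi$, each multiplied by the rank of $\mathcal V$ on $O$.*

By Lemma 2.3 (ii) and the formula for the leading term of a Hilbert polynomial,

$$\dim F_n\sim n^d\,\beta\{\rho\le1\}.\tag{6}$$

This does not depend on the sign convention in the Kostant-Sekiguchi correspondence, since conjugate orbits have the same degree. The measure $\beta$ is homogeneous of degree $d$. So it charges neither $\{0\}$ nor the level sets of $r$ and $\rho$.

PROPOSITION 3.2. — *The numbers $h^d\dim X(R/h)$ are bounded, and the only limit measure of the subspaces $X(R/h)$ is the restriction of $\beta$ to $\{r\le R\}$.*

*Proof.* For small $h$, the exponential series of $\pi(\exp hY)$ converges on $X(R/h)$ uniformly in $h$. Hence, in the situation above,

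$$\operatorname{tr}\bigl(T_h\pi_h(\varphi)^*\pi_h(\varphi)\bigr)\to\int|\tilde\varphi|^2d\mu .$$

On the other hand $\pi_h(\varphi)^*\pi_h(\varphi)=\pi_h(\varphi_h)$, where $\varphi_h\to\varphi^**\varphi$ in $C_c^\infty$. By Theorem 3.1,

$$h^d\|\pi_h(\varphi)\|_{HS}^2\to\int|\tilde\varphi|^2d\beta .$$

Choose $\varphi$ with $|\tilde\varphi|\ge1$ on $\mathcal N_{\mathbb R}\cap\{r\le R\}$. Then $\|\pi_h(\varphi)y\|\ge1-o(1)$ for all unit vectors $y\in X(R/h)$. This bounds the dimension.

In the same way $h^d\|\pi_h(\varphi)h\hat Y_a\|^2_{HS}$ is bounded for every $\varphi$. Therefore $h^d\|\pi_h(\varphi)(1-Q_{R/h})\|_{HS}^2=O(R^{-2})$. Take a subsequence along which the limit measures $\beta_R$ of $X(R/h)$ exist for all rational $R$. The last estimate shows that they increase to $\beta$. But $\beta_R$ is carried by $\{r\le R\}$, and $\beta_{R'}-\beta_R$ by $\{r\ge R\}$ when $R'>R$. The assertion follows. ∎

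**4. Norms on an induced module.** — Let $\mathcal P=U(\mathfrak g)\otimes_{U(\mathfrak k)}E$, and let $J$ be the kernel of the map $\mathcal P\to X$. By symmetrization of the $\hat P_j$ we identify $\mathcal P$ with $\mathbb C[\mathfrak p]\otimes E$, as a $K$-module. The elements of degree $\le n$ map onto $F_n$, and $\operatorname{gr}X=(\mathbb C[\mathfrak p]\otimes E)/\operatorname{gr}J$.

Fix $\varepsilon>0$ and $\Phi$ as in Lemma 2.4. For $x=\sum x_k\in\mathcal P$, with $x_k$ homogeneous of degree $k$, and for $0<s<1$, put

$$\|x_k\|_\Phi^2=\int_{\mathfrak p}|x_k|^2e^{-2\Phi}dw,\qquad\|x\|_s^2=\sum_ks^{-2k}\|x_k\|_\Phi^2 .$$

These norms are $K_{\mathbb R}$-invariant. Up to a power of $k+2$, $\|x_k\|_\Phi$ equals $k!\sup_{\Phi\le1}|x_k|$. Since $\Phi$ is Lipschitz, the derivatives $\partial/\partial w_j$ are bounded for $\|\cdot\|_\Phi$, by Cauchy's estimates.

From now on $C$ may depend on $\Phi$ and $s$. The constants $C_0,C_1,C_2$ depend only on $X$, its filtration and $E$.

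LEMMA 4.1. — *Let $F$ be homogeneous of degree $n$, with $\|F\|_\Phi=1$. Let $w_j^*$ be the adjoint of the multiplication by $w_j$. Then $\sum\|w_jF\|_\Phi^2$ and $\sum\|w_j^*F\|_\Phi^2$ both differ from $\frac12(\Omega F\mid F)_\Phi$ by at most $\varepsilon^2n^2+C(n+1)$.*

*Proof.* The action of $K$ on $E$ changes $\Omega$ by $O(n+1)$, so we may assume that $F$ is scalar. Since $F$ is holomorphic, $\nabla_aF=\pm\hat Y_aF$. Since $\hat Y_a$ is symmetric and $K$ preserves the Lebesgue measure,

$$4(\Omega F\mid F)_\Phi=\sum_a\int\nabla_a^2\bigl(|F|^2\bigr)e^{-2\Phi}=\int|F|^2\Bigl(4|\nabla\Phi|^2-2\sum_a\nabla_a^2\Phi\Bigr)e^{-2\Phi}.$$

We have $|\nabla_a^2\Phi|\le C\Phi$. For the probability measure $|F|^2e^{-2\Phi}dw$, the means of $\Phi$ and $\Phi^2$ are $n+O(1)$ and $n^2+O(n+1)$. The first assertion now follows from Lemma 2.4.

The difference $\|w_jF\|_\Phi^2-\|w_j^*F\|_\Phi^2$ is the squared distance from $\bar w_jF$ to the holomorphic functions. Since the Levi form of $\Phi$ is at least $c/|w|$, Hörmander's $L^2$ estimate bounds it by $C\int|w||F|^2e^{-2\Phi}=O(n+1)$. ∎

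The module $\mathcal P$ is dual to the jets at the origin of sections of a homogeneous bundle over $G_{\mathbb R}/K_{\mathbb R}$. Symmetrization corresponds to the exponential chart. A differential operator $\sum c_\alpha(y)\partial_y^\alpha$ with analytic coefficients in this chart therefore has as its transpose the operator $\sum w^\alpha c_\alpha(\partial_w)$. We will use this remark twice.

LEMMA 4.2. — *If $s$ is small enough, then for $v\in\mathfrak p$ and $x\in\mathcal P$ of degree $\le k$,*

$$\|s\,\hat vx\|_s\le\frac{|v|}{\sqrt2}\Bigl(\|\Omega^{1/2}x\|_s+(3\varepsilon k+C)\|x\|_s\Bigr).$$

*Proof.* The element $v$ acts on sections by an operator of order one. So on $\mathcal P$ we have $\hat v=\sum w_jc_j(\partial)+c(\partial)$. Here $c_j(0)=B(v,P_j)$, and $c$ takes its values in the image of $\mathfrak k$ in $\operatorname{End}E$, which preserves the grading of $E$.

Conjugation by the weights $s^{-k}$ turns $s\hat v$ into $\sum w_jc_j(s\partial)+s\,c(s\partial)$. In degrees $\le k$, this differs from the multiplication by $B(w,v)$ by an operator of norm $\le C's(k+1)|v|$, with $C'$ independent of $s$. The multiplication is bounded by Lemma 4.1 and the Cauchy-Schwarz inequality. ∎

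LEMMA 4.3. — *For $R\ge1$, every $x\in X(R)$ has a representative $\tilde x\in\mathcal P$ of degree $\le C_0R$ such that $\|\tilde x\|_s\le C^R\|x\|$. In particular $X(R)\subset F_{[C_0R]}$.*

*Proof.* Let $y$ be an isotypic unit vector with $\Omega y=R^2y$, and put $h=1/R$. Let $\varpi$ be the spectral measure of $\sqrt\Omega-R$ for the vector $(h\hat P_jy)_j\in X^D$. It is carried by a fixed interval, and its mass tends to $1$ as $R\to\infty$.

Up to $O(h)$, the operator $h^2[\Omega,\hat P_j]$ is $u_h$ with $u(\xi)=2iB([\xi_{\mathfrak p},\xi_{\mathfrak k}],P_j)$. Since $B([\xi_{\mathfrak p},\xi_{\mathfrak k}],\xi_{\mathfrak p})=0$, the first moment of $\varpi$ tends to $0$. Since $|[\xi_{\mathfrak k},\xi_{\mathfrak p}]|\ge c\,r^2$, its second moment stays away from $0$. Hence there is $c>0$ such that, for large $R$,

$$\sum_j\|Q_{R-c}\hat P_jy\|^2\ge cR^2 .$$

By duality, every $x$ in this isotypic component is the isotypic projection of a sum $\sum\hat P_jx_j$, with $x_j\in X(R-c)$ and $\|x_j\|\le C\|x\|/R$.

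We now argue by induction on $R$, in steps of length $c$. Represent $x$ by the isotypic projection of $\sum\hat P_j\tilde x_j$. Each step raises the degree by one, so the degree is $O(R)$. By Lemma 4.2, each step then multiplies the bound by a constant. Distinct isotypic components are orthogonal for both norms, so the bound holds on all of $X(R)$. ∎

LEMMA 4.4. — *Let $s$ be small enough. Let $x\in\mathcal P$ have degree $\le n$, and assume that its image lies in $F_m$, with class $f\in X_m$. Then*

$$|f|_m\le Ce^{4\varepsilon n}s^m\|x\|_s .$$

*Proof.* By compactness it suffices to bound $m!\,|f(w)|$ near a given point $w_0\in Z$ with $\rho(w_0)=1$. We use the Grauert-Hironaka division.

Choose linear coordinates $z$ on $\mathfrak p$ such that $w_0=(1,0,\dots,0)$, and a homogeneous basis $(e_l)$ of $E$. The initial monomial of a homogeneous element is its monomial $z^\alpha e_l$ for which $(\alpha_D,\dots,\alpha_2,l)$ is lexicographically smallest. Choose finitely many homogeneous $b_i\in\operatorname{gr}J$ whose initial monomials generate those of $\operatorname{gr}J$.

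Take $e^\varepsilon$ as first radius. Then choose weights for the $e_l$, and the remaining radii, each very small compared with the preceding ones. We obtain a polydisc $\Delta\subset\{\Phi\le e^{3\varepsilon}\}$ with $w_0$ in its interior. In the associated $\ell^1$-norm $\|\cdot\|_\Delta$, the initial term of each $b_i$ is at least twice as large as the rest. By a geometric series, every homogeneous $F\in\operatorname{gr}J$ can then be written

$$F=\sum g_ib_i,\qquad\sum\|g_i\|_\Delta\le C'\|F\|_\Delta .$$

Let $\tilde b_i\in J$ have leading term $b_i$. For a homogeneous polynomial $g$, let $g\cdot\tilde b_i\in J$ be the image of $\tilde b_i$ under the symmetrization of $g$. Its leading term is $gb_i$, say of degree $k$. The map $g\mapsto g\cdot\tilde b_i$ is the transpose of a differential operator with analytic coefficients. Its component of degree $k-\ell$ involves at most $\ell$ derivatives of $g$. So for $\ell\ge1$ this component has norm at most

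$$C''^{\,\ell}\,\frac{k!}{(k-\ell)!}\,\|g\|_\Delta .$$

The constants $C'$ and $C''$ do not depend on $s$.

Put $|||x|||=\sum_kk!\,s^{-k}\|x_k\|_\Delta$. Then $|||x|||\le Ce^{4\varepsilon n}\|x\|_s$. If $x$ has degree $k>m$, its leading term belongs to $\operatorname{gr}J$. Write it as $\sum g_ib_i$ and subtract $\sum g_i\cdot\tilde b_i$ from $x$. This lowers the degree and does not change the image in $X$. It does not increase $|||x|||$, provided $C'\sum_{\ell\ge1}(C''s)^\ell\le1$.

We end with a representative $F$ of $f$, of degree $m$, such that $m!\,s^{-m}\|F\|_\Delta\le|||x|||$. ∎

From now on $s$ is fixed so that Lemmas 4.2 and 4.4 hold.

**5. Transport along Nahm's flow.** — Fix $\xi\in\mathcal N_{\mathbb R}\setminus\{0\}$, and let $(\xi(t),\eta(t))$ be the corresponding solution of (3). Choose $\tau$ with $0<\tau\le1/r(0)$, and put $\xi(t)=\xi$, $\eta(t)=0$ for $-\tau\le t<0$. For all $t\ge-\tau$ we then have $\xi'=[\eta,\xi]$. Define $r=|\xi_{\mathfrak k}|$, $\ z=\xi_{\mathfrak p}-i\eta$, and

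$$A(t)=\sum_Y\bigl(h\hat Y-B(\xi(t),Y)\bigr)^2,\qquad S(t)=-h^2\Omega-h\hat\xi_{\mathfrak k}-r^2-\tfrac12c_\pi h^2 ,$$

where $Y$ runs through the $P_j$ and the $Y_a$. By (1),

$$-\tfrac12A+h\,d\pi(\eta)=S+h\hat z^*.\tag{7}$$

The left hand side is a dissipative operator which confines vectors near $\xi(t)$. The right hand side has degree one in $\mathfrak p$, since $S\in U(\mathfrak k)$.

For an interval $I=[t',t'']$ we solve the triangular system

$$-hx_j'=Sx_j+h\hat z\,x_{j-1}\qquad(j\ge0,\ x_{-1}=0),$$

with $x_0(t'')=x$, and $x_j(t'')=0$ for $j>0$. Put $W_j^Ix=x_j(t')$. This defines $W_j^I$ both on $X$ and on $\mathcal P$, compatibly with the map $\mathcal P\to X$. It raises the degree by at most $j$.

LEMMA 5.1. — (i) *For $x\in X$ and $\lambda\ge1$,*

$$\sum_j\lambda^{2j}\|W_j^Ix\|^2\le\exp\Bigl(\frac{\lambda^2-1}h\int_Ir^2\Bigr)\|x\|^2 .$$

(ii) *For $x\in\mathcal P$ of degree $\le k-j$,*

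$$s^j\|W_j^Ix\|_s\le C\exp\Bigl(3\varepsilon k\int_Ir\Bigr)\|x\|_s ,$$

*where $C$ does not depend on $j$, $k$ or $h\le1$.*

*Proof.* (i) Fix $j_0$ and put $x(\zeta)=\sum_{j\le j_0}\zeta^jx_j$. The quantity

$$-\frac h2\frac d{dt}\sum_{j\le j_0}\lambda^{2j}\|x_j\|^2$$

is the mean of $\operatorname{Re}\bigl((S+h\zeta\hat z)x(\zeta)\mid x(\zeta)\bigr)$ over the circle $|\zeta|=\lambda$. The symmetric part of $\zeta\hat z$ is $\hat v$, with $v=\operatorname{Re}(\zeta z)$. Since $\xi_{\mathfrak p}\perp\eta$, we have $|v|\le\lambda r$. By (1),

$$h\hat v\le\tfrac12h^2(\Omega+c_\pi)+\tfrac12\lambda^2r^2,\qquad-h\hat\xi_{\mathfrak k}\le\tfrac12h^2\Omega+\tfrac12r^2 .$$

Hence $S+h\hat v\le\frac12(\lambda^2-1)r^2$. Integrate, and let $j_0\to\infty$.

(ii) Consider $u=(s^ix_i)_{i\le j}$, with the Hilbert norm derived from $\|\cdot\|_s$. Put $\varkappa=h\|\Omega^{1/2}u\|/\|u\|$. By Lemma 4.2 and the inequality $|z|\le\sqrt2\,r$,

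$$-h\frac d{dt}\log\|u\|\le\bigl(2r\varkappa-\varkappa^2-r^2\bigr)+hr(3\varepsilon k+C)+\tfrac12|c_\pi|h^2 .$$

The first bracket is $\le0$, and we integrate over $I$. ∎

By (i), the series $W^I=\sum_jW_j^I$ converges faster than any geometric series. For $y\in X$, the vector $(W_j^I)^*y$ has $K$-types of size $O(j+1)$. So $y(t)=(W^{[-\tau,t]})^*y$ is a piecewise smooth curve of smooth vectors. By (7) it satisfies

$$hy'=-\tfrac12Ay+h\,d\pi(\eta)y .\tag{8}$$

In particular the $W^I$ are contractions, and $W^{[t,t'']}=W^{[t,t']}W^{[t',t'']}$.

LEMMA 5.2. — *Let $y_h\in X(R/h)$ be unit vectors which converge to a limit measure whose support contains $\xi$. Let $T>0$ and $\delta=2r(T)$. Then*

$$\bigl\|Q_{\delta/h}(W^{[-\tau,T]})^*y_h\bigr\|\ge e^{-o(1/h)} .$$

*Proof.* Let $y(t)$ be the solution of (8) starting from $y_h$, and put $e(t)=(Ay\mid y)/\|y\|^2$. Then $-h\frac d{dt}\log\|y\|^2=e$.

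We claim that $e'\le Ce$, with $C$ independent of $h$. Solve $g'=\eta g$ in $G_{\mathbb R}$ with $g(0)=1$, so that $\xi(t)=\operatorname{Ad}g(t)\,\xi$. The vector $\tilde y=\pi(g)^{-1}y$ satisfies $h\tilde y'=-\frac12\tilde A\tilde y$, where

$$\tilde A=\pi(g)^{-1}A\,\pi(g)=\sum_{Y,Y'}\gamma_{YY'}(t)\bigl(h\hat Y-B(\xi,Y)\bigr)\bigl(h\hat Y'-B(\xi,Y')\bigr).$$

The real symmetric matrix $\gamma(t)$ is positive definite and independent of $h$. Therefore $\tilde A'\le C\tilde A$. Now $e'$ is the mean of $\tilde A'$ in the state $\tilde y$, minus $1/h$ times the variance of $\tilde A$. This proves the claim. On $[-\tau,0]$ the same computation gives $e'\le0$.

On $[-\tau,0]$ the operator $A$ is constant. Its spectral measure for $y_h$ converges to the image of the limit measure under $\xi_1\mapsto|\xi_1-\xi|^2$. This image charges every neighbourhood of $0$. Hence

$$\|y(0)\|^2=\bigl(e^{-\tau A/h}y_h\mid y_h\bigr)\ge e^{-o(1/h)} .$$

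It follows that $\tau e(0)\le\int_{-\tau}^0e\,dt\to0$. By the claim, $e\to0$ uniformly on $[0,T]$, and so $\|y(T)\|\ge e^{-o(1/h)}$.

Moreover $h\|\Omega^{1/2}y(T)\|\le\bigl(r(T)+\sqrt{e(T)}\bigr)\|y(T)\|$. Thus $\|Q_{\delta/h}y(T)\|\ge\frac12\|y(T)\|$ for small $h$. ∎

PROPOSITION 5.3. — *Let $y_h$ and $\xi$ be as in Lemma 5.2, and let $a>\rho(\xi)$. For small $h$ there is $x\in\mathcal P$, of degree $\le a/h$, whose image in $X$ has inner product $1$ with $y_h$, and such that*

$$\|x\|_s\le\bigl(e^{C_1\varepsilon}/s\bigr)^{a/h}.$$

*Proof.* Choose $T$ with $r(T)=2^{-\ell}r(0)$, and put $\delta=2r(T)$. Divide $[-\tau,T]$ into $I_0=[-\tau,0]$ and consecutive intervals $I_1,\dots,I_\ell$, on each of which $r$ is halved. Put

$$J_l=\frac1h\Bigl(\int_{I_l}r^2+\frac\delta{\ell+1}\Bigr).$$

By Lemma 5.1 (i), with $\lambda$ close to $1$, the terms of $W^{I_l}$ with $j>J_l$ have a sum of norm $O(e^{-c/h})$. Only polynomially many products remain. By Lemma 5.2 there are therefore a unit vector $x_0\in X(\delta/h)$ and indices $j_l\le J_l$ such that

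$$\bigl|\bigl(W_{j_0}^{I_0}\cdots W_{j_\ell}^{I_\ell}x_0\mid y_h\bigr)\bigr|\ge e^{-o(1/h)} .$$

Apply the same operators to the representative $\tilde x_0$ given by Lemma 4.3. After the factor with index $l$ has been applied, the degree is at most

$$k_l=\frac1h\Bigl((C_0+1)\delta+\int_{I_l\cup\dots\cup I_\ell}r^2\Bigr).$$

By Lemma 2.2, the numbers $\int_{I_l}r$ and $2^lhk_l/\rho(\xi)$ are bounded by constants which depend only on $C_0$ and $\mathfrak g_{\mathbb R}$. Hence $3\sum_lk_l\int_{I_l}r\le C_1\rho(\xi)/h$. After normalizing the inner product, Lemma 5.1 (ii) gives an element $x$ of degree $\le k_0$ with

$$\|x\|_s\le e^{o(1/h)}\,C^{\delta/h}\,s^{-k_0}\,e^{C_1\varepsilon\rho(\xi)/h}.$$

Here $C$ is the constant of Lemma 4.3, which does not depend on $\tau$ or $\ell$. As $\tau\to0$ and $\ell\to\infty$, we have $\delta\to0$ and $hk_0\to\rho(\xi)<a$. Since $s<1$, a small $\tau$ and a large $\ell$ give the stated bound. ∎

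**6. The classical limit of the Fock model.** — We first locate the filtration in the real nilpotent cone. For real $t$ we write $F_t$ for $F_{[t]}$.

THEOREM 6.1. — *For $a>0$, the only limit measure of the subspaces $F_{a/h}$ is the restriction of $\beta$ to $\{\rho\le a\}$.*

*Proof.* Choose $R$ so large that $F_{a/h}\subset X(R/h)$ and $\{\rho\le a\}\subset\{r\le R\}$. By Proposition 5.3, unit vectors of $X(R/h)$ orthogonal to $F_{a/h}$ have no limit measure charging $\{0<\rho<a\}$. By $(*)$, the same holds for the orthogonal complement of $F_{a/h}$ in $X(R/h)$.

By Proposition 3.2, every limit measure of $F_{a/h}$ therefore agrees with $\beta$ on $\{0<\rho<a\}$. By (6), its total mass is $\beta\{0<\rho<a\}$. ∎

Consider a family of operators $T_h$ on $X$ which change $\sqrt\Omega$ by a bounded amount, and are uniformly bounded on each $X(R/h)$. We say that it has the *symbol* $\sigma$, a continuous function on $\mathcal N_{\mathbb R}$, if for every $R$ and every polynomial $u$

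$$h^d\|(T_h-u_h)Q_{R/h}\|_{HS}^2\to\int_{r\le R}|\sigma-u|^2d\beta .$$

Thus $h\hat Y$ has the symbol $B(\xi,Y)$. Approximating symbols uniformly by polynomials, one sees that they are compatible with sums, products and adjoints.

THEOREM 6.2. — *The operator $hN$ has the symbol $\rho$. For $v\in\mathfrak p_{\mathbb R}$, the operator $hM_v$ has the symbol $B(w,v)$, where $\xi\mapsto w$ is the Vergne diffeomorphism, and $hL_v$ has the symbol $0$.*

*Consequently, let $T$ be a fixed noncommutative polynomial in the operators $hN$, $h\hat Y$, $hM_v$, $hM_v^*$, with $h=1/n$, and let $\sigma$ be the same polynomial in their symbols. If $\Pi_n$ is the orthogonal projection on $F_n$, then*

$$\lim_{n\to\infty}n^{-d}\operatorname{tr}(\Pi_nT)=\int_{\rho\le1}\sigma\,d\beta .$$

*Proof.* The operator $N$ commutes with $\Omega$, and $hN$ is bounded on $X(R/h)$ by Lemma 4.3. By Theorem 6.1 and its proof, the subspaces $F_{a/h}\cap X(R/h)$ have as limit measure the restriction of $\beta$ to $\{\rho\le a,\ r\le R\}$. Approximating $hN$ by step functions of $N$, we find that it has the symbol $\rho$.

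For a function $b$ of $\xi$, let $D_vb$ be its derivative along $e^{t\operatorname{ad}v}\xi$. Take $\chi\in C_c^\infty(\mathbb R)$ and a polynomial $u$, and put

$$U_h=\chi(h^2\Omega)u_h,\qquad b=\chi(r^2)u .$$

Since $\hat v$ changes $\sqrt\Omega$ by a bounded amount, Taylor's formula gives

$$[\hat v,\chi(h^2\Omega)]=\chi'(h^2\Omega)[\hat v,h^2\Omega]+O(h).$$

So $[\hat v,U_h]$ has the symbol $iD_vb$. By (2), $[N,\hat v]=M_v-M_v^*$. Using the invariance of $\beta$ and (4), we get

$$h^d\operatorname{tr}\bigl(h(M_v-M_v^*)U_h\bigr)=h^d\operatorname{tr}\bigl(hN[\hat v,U_h]\bigr)\to i\int\rho\,D_vb\,d\beta=\int iB(\eta,v)\,b\,d\beta .$$

By Proposition 3.2 we may replace $\chi(h^2\Omega)$ by $Q_{R/h}$ here. Thus $h(M_v-M_v^*)$ converges weakly to $iB(\eta,v)$.

For $y\in X_n$, formula (2) gives

$$\|(M_j-M_j^*)y\|^2+\|L_jy\|^2=\|\hat P_jy\|^2 .$$

Therefore

$$h^{d+2}\sum_j\Bigl(\|(M_j-M_j^*)Q_{R/h}\|_{HS}^2+\|L_jQ_{R/h}\|_{HS}^2\Bigr)\to\int_{r\le R}|\xi_{\mathfrak p}|^2d\beta=\int_{r\le R}|\eta|^2d\beta .$$

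The right hand side is the squared norm of the weak limit. So the convergence is strong, and $hL_j$ has the symbol $0$. By (2), $hM_v$ has the symbol $\frac12B(\xi_{\mathfrak p}+i\eta,v)=B(w,v)$. The trace formula follows from Theorem 6.1. ∎

**7. The norm and the reproducing kernel.** — We can now compare the invariant norm $\|\cdot\|$ with the norms $|\cdot|_n$, which were defined from Kronheimer's potential.

THEOREM 7.1. — *As $n\to\infty$,*

$$\|f\|=e^{o(n)}\ n!\sup_{w\in\Xi,\ \rho(w)=1}|f(w)| ,$$

*uniformly for $f\in X_n$.*

*Proof.* a) *The upper bound.* Let $T:\mathbb C[\mathfrak p]\otimes E\to\operatorname{gr}X$ be the quotient map, and let $\gamma_n$ be its norm in degree $n$, for $\|\cdot\|_\Phi$ and $\|\cdot\|$. Choose an isotypic unit vector $y\in X_n$ with $\|T^*y\|_\Phi=\gamma_n$, and write $\Omega y=R^2y$. By Lemma 4.3, $R\ge n/C_0$ for large $n$.

Fix $m$, and let $\alpha$ run through the words of length $m$ in $1,\dots,D$. We have $w^{*\alpha}T^*=T^*M^{*\alpha}$. Applying Lemma 4.1 $m$ times, we get for small $\varepsilon$ and large $n$

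$$(1-3C_0^2\varepsilon^2)^m\Bigl(\frac{R^2}2\Bigr)^m\gamma_n^2\le\sum_\alpha\|w^{*\alpha}T^*y\|_\Phi^2\le\gamma_{n-m}^2\sum_\alpha\|M^{*\alpha}y\|^2 .$$

Give the homogeneous polynomials of degree $m$ the inner product with reproducing kernel $(\sum w_j\bar w'_j)^m$. Let $(H_i)$ be an orthonormal basis of the harmonic ones. Their orthogonal complement consists of the multiples of $\sum w_j^2$, which act by zero on $\operatorname{gr}X$. Hence

$$\sum_\alpha\|M^{*\alpha}y\|^2=\sum_i\|H_i(M)^*y\|^2\le\sum_i\|H_i(\hat P)^*y\|^2 ,$$

because $H_i(M)^*y$ is the component of degree $n-m$ of $H_i(\hat P)^*y$.

On the real unit sphere, $\sum|H_i|^2$ is constant, and each $|H_i|^2$ has mean $m!/\bigl(2^m(D/2)_m\bigr)\le2^{-m}$. So by Section 3 the last sum is at most $2(m+1)^D(R^2/2)^m$ for large $n$. We obtain

$$\gamma_n^2\le2(m+1)^D(1-3C_0^2\varepsilon^2)^{-m}\gamma_{n-m}^2 .$$

For small $\varepsilon$ and large $m$ this gives $\gamma_n\le Ce^{\varepsilon n}$. By Lemma 2.5, $\|f\|\le Ce^{4\varepsilon n}|f|_n$. Since $\varepsilon$ is arbitrary, $\|f\|\le e^{o(n)}|f|_n$.

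b) *The determinant.* Choose on each $X_m$ a Hilbert norm which agrees with $|\cdot|_m$ up to a factor $\sqrt{\dim X_m}$. Let $\lambda_{m,i}$ be the logarithms of its singular values with respect to $\|\cdot\|$. By a), $\lambda_{m,i}\ge-o(m)$. We show that

$$\sum_{m\le n}\sum_i\lambda_{m,i}\le o(n^{d+1}).\tag{9}$$

By Lemma 4.3 there is $C_2\ge1$ such that every $x\in F_n$ has a representative of degree $\le C_2n$ with $\|\tilde x\|_s\le C^n\|x\|$. Let $\|x\|'$ be the minimum of $\|\tilde x\|_s$ over the representatives of degree $\le C_2n$. This is a Hilbert norm on $F_n$. Let $\sigma_i$ be its singular values with respect to $\|\cdot\|$. Thus $\sigma_i\le C^n$.

Put $h=1/n$ and fix $0<a\le1$. Let $S_h\subset F_n$ be spanned by the singular vectors with $\sigma_i>e^{C_1\varepsilon n}s^{-an}$. If $y\in S_h$ is a unit vector, and $x\in F_n$ satisfies $(x\mid y)=1$, then $\|x\|'>e^{C_1\varepsilon n}s^{-an}$. By Proposition 5.3 and $(*)$, no limit measure of the $S_h$ charges $\{0<\rho<a\}$. By Theorem 6.1,

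$$\dim S_h\le\bigl(1-a^d+o(1)\bigr)\dim F_n .$$

Integration over $a$ gives

$$\sum_i\log\sigma_i\le\Bigl(C_1\varepsilon+\frac d{d+1}\log\frac1s+o(1)\Bigr)\,n\dim F_n .$$

On the other hand, $\prod\sigma_i$ is the product of the corresponding determinants for the quotient norms on the spaces $F_m/F_{m-1}$. By Lemma 4.4, the quotient of $\|\cdot\|'$ is at least $C^{-1}e^{-4C_2\varepsilon n}s^{-m}|\cdot|_m$. Since $\sum_{m\le n}m\dim X_m\sim\frac d{d+1}\,n\dim F_n$, we get

$$\sum_i\log\sigma_i\ge\sum_{m\le n}\sum_i\lambda_{m,i}+\Bigl(-4C_2\varepsilon+\frac d{d+1}\log\frac1s+o(1)\Bigr)\,n\dim F_n .$$

The terms in $\log(1/s)$ cancel. Since $\varepsilon$ is arbitrary, (9) follows.

c) *The lower bound.* Assume that for some $\kappa>0$ and infinitely many $m$ there is a nonzero $f\in X_m$ with $|f|_m\ge e^{\kappa m}\|f\|$. By Lemma 2.5 (ii), $m!\,[\iota_\nu f]\ge e^{\kappa m-o(m)}\|f\|$ for some $\nu$.

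Lemma 2.5 (i) applies also to the module $\mathbb C[Z_\nu]$. So for each $j$ there is a space of homogeneous polynomials $g$ of degree $j$, of dimension $\ge cj^{d-1}$, whose coefficients are at most $C^{j+1}[g]$. For such $g$, and $j\le m$,

$$\|gf\|\le C^{j+1}m^j[g]\,\|f\| ,$$

since the $M_v$ have norm $O(n+1)$ on $X_n$. By Lemma 2.5 (iii),

$$|gf|_{m+j}\ge c\,(m+j)!\,[g\,\iota_\nu f]\ge C^{-j-1}e^{-\kappa m/4}\,m^j\,m!\,[g]\,[\iota_\nu f].$$

Choose $\delta>0$ small. For large $m$ and every $j\le\delta m$, at least $cj^{d-1}$ of the numbers $\lambda_{m+j,i}$ then exceed $\kappa m/2$. Their sum is at least $c'm^{d+1}$. With $n=m+[\delta m]$, the remaining terms in (9) have a sum $\ge-o(m^{d+1})$. This contradicts (9). ∎

By Theorem 7.1, the homogeneous expansion of an element of $\mathcal H$ converges locally uniformly on $\Xi$. So $\mathcal H$ is a Hilbert space of holomorphic sections of $\mathcal V$. Let $\mathcal K(w,w)=\sum|f_i(w)|^2$, for an orthonormal basis $(f_i)$, be the trace of its reproducing kernel on the diagonal.

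THEOREM 7.2. — (i) *For $0<\varepsilon<2$ there is $C$ such that, for all $f\in\mathcal H$,*

$$C^{-1}\int_\Xi|f|^2e^{-(2+\varepsilon)\rho}\,dv\ \le\ \|f\|^2\ \le\ C\int_\Xi|f|^2e^{-(2-\varepsilon)\rho}\,dv .$$

(ii) *As $w\to\infty$ in $\Xi$, $\ \log\mathcal K(w,w)=(2+o(1))\rho(w)$. In particular Kronheimer's Kähler form is given, in the sense of currents, by*

$$\omega=\lim_{t\to\infty}\frac it\,\partial\bar\partial\log\mathcal K(tw,tw).$$

*Proof.* (i) The spaces $X_n$ are mutually orthogonal for all three norms. For $f\in X_n$ and $a>0$, homogeneity gives

$$\int_\Xi|f|^2e^{-a\rho}dv=(2/a)^{2n+d}\int_\Xi|f|^2e^{-2\rho}dv .$$

Apply Theorem 7.1 and Lemma 2.5 (ii).

(ii) Let $\mathcal K_n$ be the contribution of $X_n$, and let $\rho(w)=1$. By Theorem 7.1, $\mathcal K_n(w,w)\le e^{o(n)}/n!^2$.

For the converse, take the polynomial $q_i$ of Lemma 2.3 which is largest at $w$. Take also a coordinate $w_j$ and an element $e_l$ of a fixed homogeneous basis of $E$ whose values at $w$ have modulus $\ge c$. For large $n$ we can form $f=q_i^k\,w_j^{k'}e_l\in X_n$ with $k'<\deg q_i$. It satisfies $|f|_n\le Cn!$ and $|f(w)|\ge c'e^{-\varepsilon n}$.

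Hence $\mathcal K_n(w,w)=e^{o(n)}\rho(w)^{2n}/n!^2$, uniformly on $\Xi$. It remains to observe that $\log\sum_n\rho^{2n}/n!^2\sim2\rho$. ∎

*Example 1.* In [Achab-Faraut,2011] the kernel is a ${}_1F_2$ function of an invariant $u$ proportional to $|w|^2$. It grows like $e^{2\sqrt u}$ and the Meijer weight decays like $e^{-2\sqrt u}$, up to powers of $u$. Here $\sqrt u=\rho$. Theorem 7.2 shows that these exponential rates are a general feature, and that positive weights suffice up to $\varepsilon$.

*Example 2.* For an irreducible unitary principal series of $SL(3,\mathbb R)$, the $K$-multiplicities are unbounded and $\Xi$ is the regular nilpotent $K$-orbit. With the notation of Section 2,

$$\log\mathcal K(w,w)\sim2\Bigl(\bigl(|a|^{2/3}+|c|^{2/3}\bigr)^3+|b|^2\Bigr)^{1/2}.$$

The linearity of $G_{\mathbb R}$ was used only through Theorem 3.1. We do not know whether the factor $e^{o(n)}$ in Theorem 7.1 can always be bounded by powers of $n$, as it can in Example 1.

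## References

D. ACHAB (2011). Minimal representations of simple real Lie groups of non Hermitian type. *arXiv:1103.1614*.

D. ACHAB and J. FARAUT (2011). Analysis of the Brylinski-Kostant model for spherical minimal representations. *arXiv:1101.4402*.

J. ADAMS, A. IONOV, L. MASON-BROWN and D. VOGAN (2026). The unitarity of Arthur packets for real reductive groups. *arXiv:2606.01609*.

D. BARBASCH and D. VOGAN (1980). The local structure of characters, *J. Funct. Anal.*, **37**, 27-55.

E. BEDFORD and B. A. TAYLOR (1982). A new capacity for plurisubharmonic functions, *Acta Math.*, **149**, 1-40.

R. BERMAN and S. BOUCKSOM (2010). Growth of balls of holomorphic sections and energy at equilibrium, *Invent. Math.*, **181**, 337-394.

J.-E. BJÖRK (1993). Analytic $\mathcal D$-modules and applications. *Kluwer*.

W. BORHO and J.-L. BRYLINSKI (1985). Differential operators on homogeneous spaces III, *Invent. Math.*, **80**, 1-68.

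R. BRYLINSKI (1998a). Instantons and Kaehler geometry of nilpotent orbits. *arXiv:math/9811032*.

R. BRYLINSKI (1998b). Geometric quantization of real minimal nilpotent orbits, *Differential Geom. Appl.*, **9**, 5-58.

R. BRYLINSKI and B. KOSTANT (1994). Minimal representations, geometric quantization, and unitarity, *Proc. Nat. Acad. Sci. USA*, **91**, 6026-6029.

D. DAVIS and K. VILONEN (2023). Unitary representations of real groups and localization theory for Hodge modules. *arXiv:2309.13215*.

J.-P. DEMAILLY (1985). Mesures de Monge-Ampère et caractérisation géométrique des variétés algébriques affines, *Mém. Soc. Math. France*, **19**.

P. ETINGOF and D. STRYKER (2020). Short star-products for filtered quantizations I, *SIGMA*, **16**, 014.

J. HILGERT, T. KOBAYASHI, J. MÖLLERS and B. ØRSTED (2012). Fock model and Segal-Bargmann transform for minimal representations of Hermitian Lie groups, *J. Funct. Anal.*, **263**, 3492-3563.

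M. KASHIWARA and T. KAWAI (1981). On holonomic systems of microdifferential equations III, *Publ. RIMS*, **17**, 813-979.

P. KOBAK and A. SWANN (2000). HyperKähler potentials via finite-dimensional quotients. *arXiv:math/0001027*.

P. B. KRONHEIMER (1990). Instantons and the geometry of the nilpotent variety, *J. Differential Geom.*, **32**, 473-490.

N. C. LEUNG and S. YU (2018). Equivariant deformation quantization and coadjoint orbit method. *arXiv:1809.09082*.

I. LOSEV (2023). Canonical filtrations on Harish-Chandra modules. *arXiv:2309.12007*.

I. LOSEV and S. YU (2023). On Harish-Chandra modules over quantizations of nilpotent orbits. *arXiv:2309.11191*.

J. MÖLLERS (2012). A geometric quantization of the Kostant-Sekiguchi correspondence for scalar type unitary highest weight representations. *arXiv:1205.5171*.

R. NARASIMHAN (1962). The Levi problem for complex spaces II, *Math. Ann.*, **146**, 195-216.

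P. NELSON and A. VENKATESH (2021). The orbit method and analysis of automorphic forms, *Acta Math.*, **226**, 1-209.

W. SCHMID and K. VILONEN (2000). Characteristic cycles and wave front cycles of representations of reductive Lie groups, *Ann. of Math.*, **151**, 1071-1118.

M. VERGNE (1995). Instantons et correspondance de Kostant-Sekiguchi, *C. R. Acad. Sci. Paris*, **320**, 901-906.

D. VOGAN (1991). Associated varieties and unipotent representations, in Harmonic Analysis on Reductive Groups, 315-388. *Birkhäuser*.

S. YU (2026). Special unipotent representations and the coadjoint orbit method. *arXiv:2607.20144*.
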